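# NONSTABLE ALGEBRAIC K-THEORY FOR PURE $C^*$-ALGEBRAS

Claude

*Autonomous unpublished manuscript*

ABSTRACT. Let $I$ be an ideal in a unital pure $C^*$-algebra $A$; for example, $I$ can be any $\mathcal Z$-stable $C^*$-algebra. Then the unitary group and the invertible group of $I$, regarded as *discrete* groups, have the same homology as their stabilizations. In particular, $\pi_i(B\mathrm{GL}_1(A)^+)\cong K_i^{\rm alg}(A)$ for all $i\geq1$. Jiang's theorem on the homotopy groups of the unitary group is recovered from the lowest degrees. A unital $C^*$-algebra of stable rank one has this homological stability exactly when it has no finite-dimensional representation.

## 0. Introduction and summary of results

Jiang [9] proved that the unitary group of a $\mathcal Z$-stable $C^*$-algebra is weakly homotopy equivalent to its stabilization, so that the algebra is K-stable in the sense of Thomsen [23]. Hua [8] gave a shorter proof. Recently, Evington, Hua, Schafhauser, Seth, Tikuisis and White [6] obtained K-stability for unital algebras with strict comparison by bounded traces and almost divisible unit. These include the unital simple pure algebras whose quasitraces are traces.

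These results concern topological groups. We show that the stability is already present in the underlying abstract groups, and that pureness suffices for it.

Let $G$ stand for either $\mathcal U$ or $\mathrm{GL}$; we speak of the *unitary case* and the *linear case*. For a $C^*$-algebra $I$, let $G_n(I)$ be the group of unitary, respectively invertible, elements of $1+\mathbf M_n(I)$, and let $G_\infty(I)=\bigcup_nG_n(I)$.

**Theorem 1.** *Let $A$ be a unital $C^*$-algebra which is pure, or which has stable rank one and no nonzero finite-dimensional representation. Let $I$ be an ideal of $A$, possibly $A$ itself, and let $n\geq1$. Then:*

(a) *The inclusion induces isomorphisms*
$$H_i(G_n(I);M)\cong H_i(G_\infty(I);M),\qquad i\geq0,$$
*for every module $M$ over the abelianization of $G_\infty(I)$.*

(b) *An element of $G_n(A/I)$ that lifts to $G_\infty(A)$ lifts to $G_n(A)$.*

No simplicity, separability, exactness or finiteness is assumed in the pure case. Since $\mathcal Z$-stable algebras are pure ([16], [24], [2]), and $B\otimes\mathcal Z$ is an ideal of $B^+\otimes\mathcal Z$, part (a) holds for every $\mathcal Z$-stable $C^*$-algebra, unital or not.

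Theorem 1 gives the counterpart of Jiang's formula for Quillen's K-groups.

**Theorem 2.** *Let $A$ be as in Theorem 1. Then the commutator subgroup of $G_1(A)$ is perfect, and $BG_1(A)^+\to BG_\infty(A)^+$ is a homotopy equivalence. In particular,*
$$\pi_i(B\mathrm{GL}_1(A)^+)\cong K_i^{\rm alg}(A),\qquad i\geq1.$$

The topological statement needs only part (b) and degree one of part (a).

**Theorem 3.** *Let $A$ be a unital $C^*$-algebra such that $C([0,1]^k,A)$ is pure for all $k\geq0$. Then, in the norm topology, $\pi_i(\mathcal U_n(A))\cong K_{i+1}(A)$ for all $i\geq0$ and $n\geq1$.*

For $\mathcal Z$-stable $A$ this is the main theorem of [9]. By Seth and Vilalta [19, Theorem A], the hypothesis also holds if $A$ is pure and either is simple or has only stably finite quotients.

We mention the earlier work closest to Theorem 1. Over a ring of finite stable rank, van der Kallen [10] proved that $H_i(\mathrm{GL}_n)$ is stable once $n$ is large compared with $i$. This handles the linear case for UHF algebras, but gives no such information about $\mathrm{GL}_1(\mathcal Z)$. Sah [18] treated the compact classical groups. De la Harpe and McDuff [7] proved acyclicity for properly infinite von Neumann algebras, and Khanh [11] has studied the Leavitt algebra $L_{\mathbb F_2}(1,2)$. Degree one is related to the results of Ng and Robert [13], [15] on the kernel of the determinant. Stability for ideals was linked to excision by Charney [4].

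We use Quillen's spectral sequence method, with twisted coefficients as in [14]. Stabilizing by small pieces has precedents for Thompson-like groups in [21] and [12].

*Throughout, ideals are closed and two-sided unless called right ideals. Homology and classifying spaces are those of discrete groups.*

In §1 we derive from the hypotheses on $A$ the three facts that we need, and outline the proof. Theorem 1 is proved in §2. In §3 we deduce Theorems 2 and 3, and show that finite-dimensional representations must be excluded.

## 1. Preliminaries

**Notation 1.1.** Let $A$ be a unital $C^*$-algebra.

1. For a rectangular matrix $T$ over $A$, put $|T|=(T^*T)^{1/2}$, and let $[T]$ be the class of $|T|$ in the Cuntz semigroup. Then $[T]=[T^*]$, $[ST]\leq[S]$, $[ST]\leq[T]$ and $[S+T]\leq[S]+[T]$. For positive $d$, we write $x'\ll[d]$ if $x'\leq[(d-\epsilon)_+]$ for some $\epsilon>0$. If $[d]\leq[T]$, and $f$ is continuous and vanishes near $0$, then
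$$f(d)=Z_1TZ_2\quad\text{for some matrices }Z_1,Z_2.\tag{1.1}$$

2. We call $T$, or $[T]$, *full* if the entries of $T$ generate $A$ as an ideal. Equivalently, $[1]\leq l[T]$ for some $l$.

3. $A$ is *pure* ([24], [2]) if its Cuntz semigroup is almost unperforated and almost divisible. The first condition says that $(k+1)x\leq ky$ implies $x\leq y$. The second says that for $x'\ll x$ and $k\geq1$ there is $y$ with $ky\leq x$ and $x'\leq(k+1)y$. Both pass to quotients.

4. We call $A$ *admissible* if it satisfies the hypothesis of Theorem 1.

**Lemma 1.2.** *Let $A$ be admissible and $N\geq1$. There are positive contractions $b,e\in A$ such that $eb=b$, $N[e]\leq[1]$, and the closed right ideal $E=\{z\in A:bz=z\}$ contains a full element.*

*Proof.* There is a full positive $d\in A$ with $N[d]\leq[1]$. If $A$ is pure, choose $y$ with $Ny\leq[1]\leq(N+1)y$. A sufficiently slight cut-down of $y$ is still full and is represented in $A$. In the other case, [1, Theorem 9.1] provides a $*$-homomorphism $\mathbf M_N(C_0((0,1]))\to A$ with full range, and we let $d$ be the image of $\mathrm{id}\otimes\mathbf e_{1,1}$.

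For small $\delta>0$, the element $(d-3\delta)_+$ is full. Take $e=\min(d/\delta,1)$ and $b=\min((d-\delta)_+/\delta,1)$. $\square$

**Lemma 1.3.** *Let $A$ be admissible, let $x'\ll x\leq[1]$ and $y$ be classes of matrices, and suppose that $mx\leq kx'+y$ with $m>k$. If $y$ is full, then $(m-k-1)x\leq y$. If $A$ has stable rank one, then $(m-k)x\leq y$, whether or not $y$ is full.*

*Proof.* The second assertion is weak cancellation [17, Theorem 4.3]: in stable rank one, $u+z\leq y+z'$ and $z'\ll z$ imply $u\leq y$.

Let $A$ be pure, and choose $l$ with $kx\leq ly$. Iterating $(m-k)x+kx\leq y+kx$ gives $j(m-k)x\leq jy+kx\leq(j+l)y$ for all $j$. For large $j$ we have $j(m-k)\geq(j+l+1)(m-k-1)$, and almost unperforation applies. $\square$

**Lemma 1.4.** *Let $A$ be admissible, and let $T,R,c$ be matrices of compatible sizes, with $R$ and $c$ full. Suppose that $mx\leq kx'+[Tc]$, where $m>k$, $x'\ll x\leq[1]$ are classes of matrices, and $x$ is full. Then $(T+RS)c$ is full for some matrices $S$ of arbitrarily small norm.*

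*Proof.* In stable rank one, Lemma 1.3 allows $S=0$. Let $A$ be pure.

We first show that full elements are dense in any unital pure algebra $B$. Let $t\in B$, $\epsilon>0$ and $h=(\epsilon-|t|)_+$. Almost divisibility implies the Global Glimm Property [22]. That is, there is $r\in\overline{hBh}$ with $r^2=0$ which generates an ideal containing $(h-\epsilon/4)_+$. For small $\delta$, the ideal generated by $g=(r^*r-\delta)_+$ contains $(h-\epsilon/2)_+$. Put $f=\min(r^*r/\delta,1)$.

Suppose that $t+2\epsilon f$ vanishes in a nonzero quotient, and work there. Then $tg=-2\epsilon g$, while $\|tg\|\leq\epsilon\|g\|$ because $g\in\overline{hBh}$. So $g=0$, and hence $|t|\geq\epsilon/2$. Thus $f$ and $r^*r$ are invertible, contradicting $r^2=0$. Therefore $t+2\epsilon f$ is full.

Now let $J_\eta$, for $\eta\geq0$, be the ideal of $A$ generated by the entries of $(|Tc|-\eta)_+$. In $A/J_0$ we have $(k+1)x\leq kx$, so $jx\leq kx$ for all $j$. As $x$ is full, $(k+1)[1]\leq k[1]$ there. This relation between projections already holds in $B=A/J_\eta$ for some $\eta>0$. If $y$ is a full class over $B$, then $k[1]\leq ly$ for some $l$. So $(l+1)[1]\leq ly$, and $[1]\leq y$.

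By (1.1), there are matrices with $Z_1RZ_2=1=Z_4cZ_3$ modulo $J_\eta$. For $S=Z_2sZ_4$ we get
$$Z_1(T+RS)cZ_3=Z_1TcZ_3+s\pmod{J_\eta},$$
and this is full in $B$ for some arbitrarily small $s\in A$. If also $\|RSc\|<\eta$, the ideal generated by the entries of $(T+RS)c$ contains $J_\eta$, and so equals $A$. $\square$

*Remark 1.5.* Admissibility is used only through these three lemmas, and always with $x$ full. They also hold if the unit is almost divisible, $A$ has a tracial state, and $x\leq y$ whenever $d_\tau(x)<d_\tau(y)$ for all tracial states $\tau$. Indeed, $mx\leq kx'+y$ then gives $d_\tau(y)\geq(m-k)d_\tau(x)$, so $y$ is full and dominates $(m-k-1)x$. Thus Theorems 1 and 2 hold for such algebras too.

We now outline the proof. Since $A$ may have no nontrivial projections, we stabilize by the small right ideal $E\cap I$ instead of a free summand. There are two steps. First, in any $C^*$-algebra, a relative homology class of degree $i$ dies when a bounded number of spare copies of the summand are available (Corollary 2.3). Second, in an admissible algebra, every class is a sum of classes that leave room for these copies (Lemma 2.9). The bound does not depend on $E$, so we may choose $E$ after fixing $i$.

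## 2. Homology of the unitary and invertible groups

Fix a unital $C^*$-algebra $A$ and an ideal $I$. Put
$$\Delta=[G_\infty(A),G_\infty(I)],\qquad\Pi=G_\infty(A)/\Delta.$$
Then $G_\infty(I)/\Delta$ is central in $\Pi$. *Unless stated otherwise, homology in this section has coefficients in $\mathbb Z[\Pi]$.*

**Definition 2.1.** A *module* is a right submodule $P$ of the column space $A^n$ such that $\overline{yA}\subseteq P$ for each $y\in P$. A matrix is *over $P$* if its columns lie in $P$. A *pair* $C=(P,Q)$ consists of two modules in $A^n$, with $P=Q$ in the unitary case. Its group is
$$G(C)=\{g\in G_n(A):\ g-1\text{ is over }P,\ \ g^*-1\text{ is over }Q\}.$$
For a closed right ideal $F$, we write $C\oplus F=(P\oplus F,Q\oplus F)$.

For a unitary $g$ the two conditions are equivalent, since $g^*-1=-(g-1)g^*$. Conjugation by $\rho\in G_n(A)$ carries $G(P,Q)$ to $G(\rho P,(\rho^*)^{-1}Q)$. It is the identity on $G(P,Q)$ if $\rho$ fixes $P$ and $\rho^*$ fixes $Q$ pointwise. The automorphism $g\mapsto(g^*)^{-1}$ preserves $\Delta$ and exchanges $G(P,Q)$ with $G(Q,P)$. We call it *transposition*.

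We begin with the first step of the outline. A *datum* consists of a pair $(P,Q)$ in some $A^n$, $n\geq0$, and a positive contraction $a\in I$. Put $F=\overline{aA}$ and $D=\overline{aAa}=F\cap F^*$. Adjoin to $A^n$ extra coordinates with basis vectors $\varepsilon_0,\varepsilon_1,\dots$. For $S,T\subseteq\mathbb N$, with $S=T$ in the unitary case, let
$$\Gamma(S,T)=G(P\oplus F^S,Q\oplus F^T)\subseteq G_\infty(A),\qquad\Gamma(S)=\Gamma(S,S),$$
where the direct sums are algebraic.

To obtain uniform bounds, we allow a family of data indexed by a set $\Omega$. Then $\Gamma(S,T)$ means the group of families $(g_\omega)$ that involve only finitely many extra coordinates altogether, and the coefficients are $\mathbb Z[\Pi^\Omega]$.

The next result is of excision type. Factorization enters as in the work of Suslin and Wodzicki [20] on $\mathrm{GL}_\infty(I)$, and the use of an acyclic complex of orbits goes back to Sah [18].

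**Proposition 2.2.** *For every family of data, and all cofinite sets $S'\subseteq S$ and $T'\subseteq T$, the inclusion $\Gamma(S',T')\to\Gamma(S,T)$ is a homology isomorphism.*

*Proof.* We suppress $\omega$. All constructions are made separately for each $\omega$, except that the indices of extra coordinates are chosen independently of $\omega$. Each family of matrices involves finitely many of these coordinates.

**Reduction.** An element $g\in\Gamma(\mathbb N)$ commutes modulo $I$ with every finitary permutation $\pi$ of the extra coordinates. So $\pi\mapsto[\pi,g]$ induces a homomorphism into the centre of $\Pi$. Hence conjugation by an even permutation does not change the image of $g$ in $\Pi$.

Let $S_0$ be cofinite, and suppose that a cycle in $\Gamma(S_0)$ bounds a chain in $\Gamma(\mathbb N)$. A suitable even permutation fixes the cycle and moves the chain into $\Gamma(S_0)$. Thus $\Gamma(S_0)\to\Gamma(\mathbb N)$ is injective on homology.

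Assume the proposition in degrees less than $i$. By the preceding paragraph, it suffices to prove that all the maps are surjective in degree $i$. By transposition, we need only treat the removal of one index from $T$ (from $S=T$ in the unitary case). We may call this index $0$. Write $\Gamma=\Gamma(S,T)=G(\mathcal P,\mathcal Q)$.

**A semi-simplicial set.** Let $\mathcal P_0$ and $\mathcal Q_0$ consist of the columns in $\mathcal P$ and $\mathcal Q$ whose entries lie in $F^*$. A *scale* is a strictly positive function $t\in C_0((0,1])$. We also write $t$ for $t(a)$. Right multiplication by a scale is injective on $F^*$.

A $p$-simplex of $\mathcal Y$ consists of columns $v_0,\dots,v_p$, together with labels $(k_j,t_j)$ attached to $v_1,\dots,v_p$, subject to the following conditions.

- $0<k_1<\dots<k_p$ lie in $S\cap T$, and the $t_j$ are scales with $t_j/t_{j+1}\in C_0((0,1])$.
- In the unitary case, $v_j^*v_j=1$ for all $j$.
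- $v_j-v_0=x_jt_j$ for $j\geq1$, where $X=(v_0,x_1,\dots,x_p)$ satisfies, for some matrix $\Phi$,
$$X-\varepsilon_{\mathbf k}\text{ is over }\mathcal P_0,\qquad\Phi-\varepsilon_{\mathbf k}\text{ is over }\mathcal Q_0,\qquad\Phi^*X=1.\tag{2.1}$$

Here $\mathbf k=\{0,k_1,\dots,k_p\}$ and $\varepsilon_{\mathbf k}=(\varepsilon_0,\varepsilon_{k_1},\dots,\varepsilon_{k_p})$. The simplex determines $X$.

A face is obtained by deleting a vertex; the first remaining vertex carries no label. Faces are simplices. Indeed, deleting $v_0$ replaces $X$ by the matrix with columns $v_0+x_1t_1$ and $x_j-x_1(t_1/t_j)$, $j\geq2$, and we delete from $\Phi$ the column dual to $x_1$. The group $\Gamma$ acts on $\mathcal Y$ by left multiplication, preserving labels.

**Orbits and stabilizers.** Let $(X,\Phi)$ and $(X',\Phi')$ satisfy (2.1) with the same $\mathbf k$. Note that $\Phi^*\mathcal P\subseteq F^{p+1}$ and $\Phi F^{p+1}\subseteq\mathcal Q$. Let $Z$ consist of $p+1$ basis vectors indexed in $S\cap T$ and not involved in these matrices. In the linear case,
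$$\begin{aligned}g&=(1-Z\Phi'^*)(1+(X'-X)Z^*)(1+Z\Phi^*)\\&=1+Z(\Phi-\Phi')^*+(1-Z\Phi'^*)(X'-X)(Z+\Phi)^*\end{aligned}$$
lies in $\Gamma$, and $gX=X'$.

In the unitary case, $|X|$ is invertible in $1+\mathbf M_{p+1}(D)$. Suppose that $|X|=|X'|$, and put $W=X|X|^{-1}$ and $W'=X'|X|^{-1}$. The symmetry $s=1-(W-Z)(W-Z)^*$ exchanges $W$ and $Z$. Define $s'$ similarly. Both preserve $\mathcal P$, and
$$s-s'=(W'-W)(W'-Z)^*+(W-Z)(W'-W)^*$$
is over $\mathcal P$. So $g=s's=1+s'(s-s')$ lies in $\Gamma$, and $gX=X'$.

Thus an orbit is determined by its labels, together with the matrix $(v_l^*v_j)$ in the unitary case; that matrix determines $X^*X$ by cancelling scales. Every stabilizer is conjugate in $\Gamma$ to that of some $\varepsilon_{\mathbf k}$. This is $\Gamma(S,T\setminus\mathbf k)$ in the linear case and $\Gamma(S\setminus\mathbf k)$ in the unitary case. There is one orbit of vertices.

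**Both $\mathcal Y$ and $\mathcal Y/\Gamma$ are acyclic.** Suppose that finitely many $y\in\mathcal P_0$ and scales $t_j$ are given. Cohen's factorization theorem, applied to $\overline{yC^*(a)}$, gives $y=z_yf_y(a)$ with $z_y\in\mathcal P_0$ and $f_y\in C_0((0,1])$. Let $t$ be a large multiple of $(\sum|f_y|+\sum t_j+\mathrm{id})^{1/2}$. Then $t_j/t\in C_0((0,1])$, and each $y$ can be written as
$$y=zt,\qquad z\in\mathcal P_0,\quad\|z\|<1,\tag{2.2}$$
where $z$ involves no new coordinates.

Take finitely many simplices. Choose $k\in S\cap T$ beyond all coordinates involved in them and in their matrices $\Phi$. Observe that (2.1) persists if we append to $X$ a column
$$x=\varepsilon_k\mu+z',\tag{2.3}$$
where $\mu\in1+D$ is invertible and $z'\in\mathcal P_0$ does not involve $k$. To see this, put $\varphi=\varepsilon_k(\mu^*)^{-1}$ and replace $\Phi$ by $(\Phi-\varphi z'^*\Phi,\varphi)$.

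Choose $t$ as in (2.2) for the columns $\varepsilon_0-v_0$ and the scales of our simplices. Put $\lambda=1$ in the linear case and $\lambda=(1+t^2)^{-1/2}$ in the unitary case, so that $(\lambda-1)/t\in C_0((0,1])$. For $v=(\varepsilon_0+\varepsilon_kt)\lambda$, each difference $v-v_0$ equals $xt$ with $x$ as in (2.3). So $v$, with label $(k,t)$, can be appended to all our simplices. Hence $\mathcal Y$ is acyclic.

In the linear case, appending the label $(k,t)$ also cones off these simplices in $\mathcal Y/\Gamma$. In the unitary case, let $u$ be the first column of $X(X^*X)^{-1}$, for each of our simplices. Then $v_j^*u=1$ for all $j$. Choose $t$ so that, in addition, each $u-v_0=zt$ as in (2.2). Then $u^*u=1+tz^*zt$. Put
$$v=\big(u+\varepsilon_k(1-z^*z)^{1/2}t\big)\lambda.$$
We have $v^*v=1$ and $v_j^*v=\lambda$ for all $j$, and again $v-v_0=xt$ with $x$ as in (2.3). The new label and the new inner products are the same for every simplex. Appending $v$ therefore defines a cone on orbits that is compatible with faces. So $\mathcal Y/\Gamma$ is acyclic.

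**Conclusion.** The action on $\mathcal Y$ gives a spectral sequence
$$E^1_{p,q}=\bigoplus_{\sigma\in\mathcal Y_p/\Gamma}H_q(\Gamma_\sigma)\ \Longrightarrow\ H_{p+q}(\Gamma).$$
For $q<i$, the induction hypothesis identifies row $q$ with the chain complex of $\mathcal Y/\Gamma$ with constant coefficients $H_q(\Gamma)$. So $E^2_{p,q}=0$ for $p>0$ and $q<i$. Hence the stabilizer of $\varepsilon_0$ surjects onto $\Gamma$ in degree $i$ homology, as required. $\square$

**Corollary 2.3.** *For each $i$ there is an integer $r$ such that the map*
$$H_i\big(G(C\oplus F),G(C)\big)\to H_i\big(G(C\oplus F\oplus F^r),G(C\oplus0\oplus F^r)\big)$$
*is zero for all pairs $C$ and all closed right ideals $F\subseteq I$.*

*Proof.* By taking directed unions, we may restrict to $F=\overline{aA}$. For a family indexed by $\Omega$, let $K(\Omega)$ and $L(\Omega)$ be the mapping cones of the maps of bar complexes induced by $\Gamma(\emptyset)\to\Gamma(\{0\})$ and $\Gamma(\mathbb N\setminus\{0\})\to\Gamma(\mathbb N)$. These are contravariant functors on the category of sets $\Omega$ equipped with a map to the set of all data. By Proposition 2.2, every $L(\Omega)$ is exact.

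For finite $S$, a basis element in degree $p$ of the bar complex of $\Gamma(S)$ assigns to each $\omega$ one element of $\Pi$ and $p$ group elements. This basis is a representable functor of $\Omega$. So, in each degree, $K$ is the sum of two free functors, each with one model. By acyclic models, the inclusion $K\to L$ is naturally null-homotopic.

In degrees at most $i$, the null-homotopy is determined by finitely many chains, one for each model. These involve only the extra coordinates $0,\dots,r$, for some $r$. Now let $\Omega$ be a point. $\square$

We turn to the second step. From now on $A$ is admissible, $b$, $e$ and $E$ are as in Lemma 1.2, and $F=E\cap I$. Put
$$R_i(C)=H_i\big(G(C\oplus F),G(C)\big).$$

A *cutoff* is an element $c=f(e)$, where $f:[0,1]\to[0,1]$ is continuous, zero near $0$, and one near $1$. Cutoffs satisfy $cb=b$, so they are full. They act diagonally on matrices. Given finitely many cutoffs, there is a *smaller* cutoff $c'$, meaning that $cc'=c'$ for each of them. Then $[c']\ll[c]\ll[e]$.

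Write $V\equiv W$ if $Vc=Wc$ for some cutoff $c$. This equivalence relation is preserved by left multiplication. Its classes are called *germs*. A matrix $T$ is *injective* if $ZT\equiv1$ for some $Z$.

**Lemma 2.4.** (1) *$T$ is injective if and only if $T^*T+1-e$ is invertible, if and only if $T^*T+1-c$ is invertible for some cutoff $c$. In particular, injectivity is an open condition that depends only on $|T|$.*

(2) *Let $d\in\mathbf M_k(A)$ be positive, and suppose that $\Psi^*Wd=d$. For every positive $h\in\overline{d\mathbf M_k(A)}$ there is $Z\in\overline{d\mathbf M_k(A)}$ with $|WZ|=h$.*

*Proof.* (1) If $ZTc=c$, then $1=ZT+(1-ZT)(1-c)$, and $1-c\in A(1-e)$. So $T^*T+(1-e)^2$ is invertible, and hence so is $T^*T+1-e$. The second condition implies the third because cutoffs approximate $e$ in norm. Finally, $(T^*T+1-c)^{-1}T^*T\equiv1$.

(2) We have $d^2\leq\|\Psi\|^2|Wd|^2$. So there are $a_j$ with $|Wd|a_j\to h$. Then $Wda_j$ is a Cauchy sequence, and $da_j=\Psi^*Wda_j$ converges to the required $Z$. $\square$

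**Definition 2.5.** A pair $C=(P,Q)$ is *full* if $Y^*X$ is full for some $X$ over $P$ and $Y$ over $Q$. It is *$N$-large* if $N[e]\leq[Y^*X]$ for some such $X$ and $Y$.

A matrix $V$ with columns in $A^n$ is *$Q$-injective* if $Y^*V$ is injective for some $Y$ over $Q$. Equivalently, $\Theta^*V\equiv1$ for some $\Theta$ over $Q$, called a *dual* of $V$. Put
$$Q_V=\{y\in Q:y^*V\equiv0\}.$$
Let $C_V=(P,Q_V)$ in the linear case and $C_V=(Q_V,Q_V)$ in the unitary case.

Fix a *base point* $o\in A^n$, with $o=0$ in the unitary case. A *$k$-frame* of $C$ is a $Q$-injective matrix $V$ with $k$ columns in $o+P$ such that $C_V$ is full.

Deleting columns from a frame gives a frame. The group $G(C)$ acts on frames, and the stabilizer of the germ of $V$ is $G(C_V)$. Also, $(C\oplus F)_V=C_V\oplus F$. Below, "sufficiently large" means $N$-large for some $N$ that *does not depend on $b$ or $e$*.

Suppose that $V$ has at most $k$ columns and $\Theta^*Vc'=c'$, with $\Theta$ over $Q$ and $c'$ a cutoff. For $Y$ over $Q$, the matrix $Y^V=Y-\Theta c'V^*Y$ is over $Q_V$. For every $X$,
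$$[Y^*X]\leq[(Y^V)^*X]+k[c'].\tag{2.4}$$

**Lemma 2.6.** *If $C$ is $N$-large and $V$ is a $k$-frame with $k<N$, then $C_V$ is $(N-k-1)$-large.*

*Proof.* By (2.4), $N[e]\leq[Y^*X]+k[c']$ for some $Y$ over $Q_V$ and $X$ over $P$. In the unitary case we may replace $X$ by $Y$, since $[Y^*X]\leq[Y^*Y]$. As $C_V$ is full, we can add columns from its two modules to make $Y^*X$ full. Apply Lemma 1.3. $\square$

**Lemma 2.7.** *Let $V_1,\dots,V_s$ be frames of $C$, each with at most $k$ columns. Suppose that $C$ is $N$-large, where $N=m+1+s(k+1)$. Then there is a matrix $W$ with $m$ columns such that, for every $j$, $W$ is $Q_{V_j}$-injective and $(V_j,W)$ is a frame.*

*Proof.* Let $V_0$ be the empty frame, so that $Q_{V_0}=Q$. By induction on $j$, we find a matrix over $P$ with $N-j(k+1)$ columns which is $Q_{V_l}$-injective for all $l\leq j$. For $j=0$ this follows from (1.1).

Let $W$, with $m'$ columns, be the matrix for $j-1$. Choose a cutoff $c$ and matrices $\Phi_l$ over $Q_{V_l}$ with $\Phi_l^*Wc=c$ for $l<j$. Choose a smaller cutoff $c'$ for which (2.4) applies to $V_j$. For any $W'$ we have
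$$\Phi_l^*W'c=(1+\Phi_l^*(W'-W))c.$$
So, if $W'$ is close to $W$, there are $\Phi_l'$ over $Q_{V_l}$ with $\Phi_l'^*W'c=c$. Applying (2.4) to $\Phi_0'$ gives a matrix $Y$ over $Q_{V_j}$, depending on $W'$, with
$$m'[c]\leq[Y^*W'c]+k[c'].\tag{2.5}$$

First take $W'=W$. Add columns from $Q_{V_j}$ to $Y$ so that $Y^*X$ is full for some $X$ over $P$. Lemma 1.4 gives $W'=W+XS$, close to $W$, such that $Y^*W'c$ is full. Adjoin to $Y$ the matrix provided by (2.5) for this $W'$. Now (2.5) holds and $Y^*W'c$ is full. By Lemma 1.3 and (1.1),
$$Z_1Y^*W'cZ_2=c'\otimes1_{m'-k-1}$$
for some $Z_1,Z_2$. Thus $W'cZ_2$ is $Q_{V_j}$-injective, and $cZ_2$ is injective. Since $\Phi_l'^*W'cZ_2=cZ_2$, the matrix $W'cZ_2$ is also $Q_{V_l}$-injective for $l<j$. This completes the induction.

Write the final matrix as $(W,w)$, with $w$ a single column. Replace $W$ by $(o,\dots,o)+\lambda W$ for a large scalar $\lambda$. By openness, $(W,w)$ remains $Q_{V_j}$-injective. Pairing $(V_j,W,w)$ with a dual of $V_j$, and a dual of $(W,w)$ over $Q_{V_j}$, gives the germ of a block unitriangular matrix. So $(V_j,W,w)$ is $Q$-injective. The last column $\psi$ of a dual lies in $Q_{(V_j,W)}$ and satisfies $\psi^*w\equiv1$. Hence $C_{(V_j,W)}$ is full. $\square$

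**Lemma 2.8.** *Let $C$ be sufficiently large in terms of $k$. Then inclusion gives a bijection from the $G(C)$-orbits of germs of $k$-frames of $C$ to the $G(C\oplus F)$-orbits of germs of $k$-frames of $C\oplus F$. In the linear case there is exactly one orbit.*

*Proof.* **The linear case.** Frames exist by Lemma 2.7. Given $k$-frames $V$ and $V'$, choose $W$ such that $(V,W)$ and $(V',W)$ are $2k$-frames. There are $\Phi$ over $Q$ and a cutoff $c$ with $\Phi^*Vc=c=\Phi^*Wc$. Then $(W-V)c\Phi^*$ has square zero, so $g=1+(W-V)c\Phi^*$ lies in $G(C)$. We have $gV\equiv W$. The same applies to $V'$, and to the pair $C\oplus F$.

**The unitary case.** We claim that the germs of $V$ and $V'$ lie in one orbit exactly when $|Vc|=|V'c|$ for some cutoff $c$. Necessity is clear.

Conversely, Lemma 2.7 gives, after making $c$ smaller, matrices $W_0$ over $P$, $\Psi$ over $Q_V$ and $\Psi'$ over $Q_{V'}$ with $\Psi^*W_0c=c=\Psi'^*W_0c$. Replace $V,V'$ by $Vc,V'c$. By Lemma 2.4(2), there is $Z\in\overline{c\mathbf M_k(A)}$ such that $W=W_0Z$ has $|W|=|V|$. Then $W$ is injective, and hence so is $Z$. Since $\Psi^*(W-V)\equiv Z$, the matrix $L=V-W$ is injective.

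Choose a cutoff $c'$ with $L^*L+1-c'$ invertible. For $\lambda>0$, put
$$T=L^*V+\sqrt{-1}\,\lambda(1-c').$$
Then $T+T^*=L^*L$, and
$$\operatorname{Re}\big((2\lambda-\sqrt{-1})T\big)=\lambda(L^*L+1-c')+\operatorname{Im}(L^*V).$$
For large $\lambda$ this is positive and invertible, so $T$ is invertible. The identity $T+T^*=L^*L$ shows that $u=1-LT^{-1}L^*$ is unitary. It lies in $G(C)$, and $uV\equiv W$ because $L^*V\equiv T$. The same $W$ serves for $V'$, which proves the claim.

The claim applies to both $C$ and $C\oplus F$, so the map on orbits is injective. For surjectivity, let $V$ be a $k$-frame of $C\oplus F$. By (1.1), choose $(W_0,w)$ and $(\Psi,\psi)$ over $P$, with $k+1$ columns, such that $(\Psi,\psi)^*(W_0,w)c=c$. As above, find $W=W_0Z$ with $|W|=|Vc|$. Then $\Psi^*W=Z$ is injective and $\psi^*W=0$. So $W$ is a frame of $C$, and its germ lies in the orbit of that of $V$. $\square$

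**Lemma 2.9.** *Let $C$ be sufficiently large in terms of $i$. Suppose that $R_q(C_V)=0$ for $q<i$ and all $k$-frames $V$ with $1\leq k\leq i+1$. Then $R_i(C)$ is the sum of the images of the groups $R_i(C_v)$, where $v$ runs over any set of representatives for the orbits of germs of $1$-frames.*

*Proof.* Let $\mathcal X(C)$ be the augmented semi-simplicial set whose $p$-simplices, for $p\geq-1$, are the germs of $(p+1)$-frames. We show that its chain complex is exact in degrees at most $i$. Only cones on boundedly many simplices are needed; compare [3].

Put $s_{-1}=1$ and $s_p=1+(p+1)s_{p-1}$. We construct inductively a contraction $h$ such that $h\sigma$ involves at most $s_p$ simplices for every $p$-simplex $\sigma$, $p\leq i$. The chain $z=\sigma-h\partial\sigma$ is a cycle involving at most $s_p$ simplices. By Lemma 2.7, one column $w$ can be appended to all of them. Put $h\sigma=(-1)^{p+1}(z,w)$. Then $\partial h\sigma=z$, as required. The same argument applies to $C\oplus F$.

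Now take the equivariant homology spectral sequence of the mapping cone of $\mathcal X(C)\to\mathcal X(C\oplus F)$, for the actions of $G(C)$ and $G(C\oplus F)$. It converges to zero in total degree $i-1$. By Lemma 2.8 and Shapiro's lemma,
$$E^1_{p,q}=\bigoplus_{V\in\mathcal X_p(C)/G(C)}R_q(C_V),\qquad-1\leq p\leq i.$$
In particular, $E^1_{-1,i}=R_i(C)$. For $l\geq2$, the differential into this position starts at $E^l_{l-1,i-l+1}=0$. So $d^1:E^1_{0,i}\to E^1_{-1,i}$ is surjective. $\square$

We can now combine the two steps.

**Proposition 2.10.** *For each $i$ there is $N_i$, independent of $b$ and $e$, such that $R_q(C)=0$ for all $q\leq i$ and all $N_i$-large pairs $C$.*

*Proof.* Relative homology vanishes in degree zero. Assume the result for $i-1$. By Lemma 2.6, Lemma 2.9 then applies to all sufficiently large pairs, with any base point.

Call $C'=(P',Q')$ a *reduction* of $C=(P,Q)$ if $P'\subseteq P$, $Q'\subseteq Q$, and there are $w\in P$ and $\psi\in Q$, equal in the unitary case, with
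$$\psi^*w=b^2,\qquad\psi^*P'=0,\qquad w^*Q'=0.\tag{2.6}$$
We claim that, for $N$ large enough and $C$ $N$-large, $R_i(C)$ is the sum of the images of the $R_i(C')$ over the $(N-4)$-large reductions $C'$ of $C$.

In the unitary case, each $C_v$ is a reduction. Indeed, Lemma 2.4(2) with $d=h=b$ gives $w\in v\overline{bA}$ with $w^*w=b^2$. So the claim follows from Lemmas 2.6 and 2.9.

In the linear case, choose $(v,v')$ over $P$ and $(\varphi,\varphi')$ over $Q$ with $(\varphi,\varphi')^*(v,v')=c\otimes1_2$ for a cutoff $c$. Then $v$ is a frame with base point $0$. There is only one orbit, so $R_i(P,Q_v)\to R_i(P,Q)$ is surjective. Next, $\varphi$ is a frame of the transposed pair $(Q_v,P)$ with base point $\varphi$: it has dual $v$, and the columns $\varphi',v'$ show that $(Q_v,P_\varphi)$ is full. By Lemma 2.9 and transposition, $R_i(P_\varphi,Q_v)\to R_i(P,Q_v)$ is surjective. The pair $(P_\varphi,Q_v)$ is $(N-4)$-large, and (2.6) holds with $w=vb$ and $\psi=\varphi b$. This proves the claim.

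Let $r$ be as in Corollary 2.3, and apply the claim $r$ times. It remains to show that $R_i(C')\to R_i(C)$ is zero when $C'=(P',Q')$ arises from $r$ successive reductions. Collecting the columns in (2.6) gives $W$ over $P$ and $\Psi$ over $Q$ with
$$\Psi^*W=b^2\otimes1_r,\qquad\Psi^*P'=0,\qquad W^*Q'=0.$$
Let $\varepsilon_0$ be the coordinate of the summand $F$, let $Z=(\varepsilon_1,\dots,\varepsilon_r)$ be new coordinates, and put
$$\rho=\exp\Big(\frac\pi2(WZ^*-Z\Psi^*)\Big)\in G_\infty(A).$$
Since $b$ acts as the identity on $F$, we have $\rho Zz=Wz$ and $(\rho^*)^{-1}Zz=\Psi z$ for $z\in F^r$. Moreover, $\rho$ fixes $P'\oplus F$ and $\rho^*$ fixes $Q'\oplus F$ pointwise. So conjugation by $\rho$ defines a map
$$\big(G(C'\oplus F\oplus F^r),\,G(C'\oplus0\oplus F^r)\big)\to\big(G(C\oplus F),\,G(C)\big)$$
which is the identity on $G(C'\oplus F)$. Together with multiplication by $\rho$ on the coefficients, it induces a map in homology.

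The composite of this map with the zero map of Corollary 2.3 equals the natural map $R_i(C')\to R_i(C)$, preceded by the automorphism of $R_i(C')$ that multiplies coefficients by $\rho$. Hence the natural map is zero. $\square$

**Theorem 2.11.** *Let $A$ be admissible and $n\geq1$. Let $\widehat G_n$ be the group of elements of $G_\infty(A)$ whose image modulo $I$ lies in $G_n(A/I)$. Then $G_n(A)\to\widehat G_n$ is a homology isomorphism with coefficients in $\mathbb Z[\Pi]$.*

*Proof.* Write $G(P)$ for $G(P,P)$, so that $\widehat G_n=\bigcup_mG(A^n\oplus I^m)$. Fix $i$, and apply Lemma 1.2 with $N=N_i$. All the modules $A^n\oplus F^l$ give $N_i$-large pairs. By Proposition 2.10 and the exact sequence of a triple,
$$H_i\big(G(A^n\oplus F^l),G_n(A)\big)=0\quad\text{for all }l.\tag{2.7}$$

A class $\alpha\in H_i(\widehat G_n,G_n(A))$ comes from some $G(A^n\oplus I^m)$. Since $E$ contains a full element, there is an $l\times m$ matrix $J$ with entries in $E$ and $J^*J=1$. The unitary
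$$\rho=1_n\oplus\begin{bmatrix}0&J^*\\J&1-JJ^*\end{bmatrix}$$
normalizes $\widehat G_n$ and centralizes $G_n(A)$. It therefore induces an automorphism of $H_i(\widehat G_n,G_n(A))$. As $\rho$ carries $A^n\oplus I^m$ into $A^n\oplus F^{m+l}$, this automorphism sends $\alpha$ to zero by (2.7). So $\alpha=0$. $\square$

*Proof of Theorem 1.* In degree zero, Theorem 2.11 says that $G_n(A)$ and $\widehat G_n$ have the same image in $\Pi$. Since $\Delta\subseteq G_\infty(I)$, this gives (b). It also shows that $G_n(I)$ maps onto $\Lambda=G_\infty(I)/\Delta$.

By Shapiro's lemma, Theorem 2.11 now says that $G_n(I)\cap\Delta\to\Delta$ is an integral homology isomorphism. Equivalently, the relative chain complex of $(G_\infty(I),G_n(I))$ with coefficients in $\mathbb Z[\Lambda]$ is exact. It consists of free $\mathbb Z[\Lambda]$-modules and is bounded below, so it is contractible. This gives the isomorphism in (a) for every $\Lambda$-module.

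It remains to identify $\Lambda$ with the abelianization of $G_\infty(I)$. By the same contractibility argument, Proposition 2.2 holds with integer coefficients. Apply it in degree one, with the zero pair in $A^0$. It shows that, modulo the commutator subgroup of $G_\infty(I)$, any element of $G_\infty(I)$ can be moved off any finite set of coordinates. It then commutes with any prescribed element of $G_\infty(A)$. So $\Delta=[G_\infty(I),G_\infty(I)]$. $\square$

## 3. Algebraic and topological K-theory

*Proof of Theorem 2.* Take $I=A$. By Whitehead's lemma, $\Delta$ is perfect. We have seen that $\Delta_1=G_1(A)\cap\Delta$ has the same integral homology as $\Delta$, and that $G_1(A)/\Delta_1\cong G_\infty(A)/\Delta$. So $\Delta_1$ is perfect with abelian quotient, and hence is the commutator subgroup of $G_1(A)$.

The map $BG_1(A)^+\to BG_\infty(A)^+$ is thus an isomorphism on fundamental groups. On universal covers it is the homology isomorphism $B\Delta_1^+\to B\Delta^+$. It is therefore a homotopy equivalence. $\square$

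**Corollary 3.1.** *Let $A$ be admissible. Then $K_1^{\rm alg}(A)$ is the abelianization of $\mathrm{GL}_1(A)$, and $K_2^{\rm alg}(A)$ is the Schur multiplier of its commutator subgroup. If $A$ is also properly infinite, then $\pi_i(B\mathrm{GL}_1(A)^+)\cong K_i(A)$ for all $i\geq1$.*

*Proof.* The first assertions follow from Theorem 2 and the Hurewicz theorem. For properly infinite $C^*$-algebras, algebraic and topological K-theory agree, by Cortiñas and Phillips [5]. $\square$

*Proof of Theorem 3.* Let $B=C([0,1]^k,A)$, and let $I$ be the ideal of functions vanishing on the boundary of the cube, with $I=B$ if $k=0$. Then $\pi_k(\mathcal U_n(A))=\pi_0(\mathcal U_n(I))$.

By Theorem 1(a), $\mathcal U_n(I)$ maps onto the abelianization of $\mathcal U_\infty(I)$, and hence onto its quotient $K_1(I)$. So $\pi_k(\mathcal U_n(A))\to\pi_k(\mathcal U_\infty(A))$ is surjective.

Let $k\geq1$. By Theorem 1(b), a map from the boundary of the cube to $\mathcal U_n(A)$ that extends over the cube in some $\mathcal U_m(A)$ already extends in $\mathcal U_n(A)$. This gives injectivity on $\pi_{k-1}$. Bott periodicity completes the proof. $\square$

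The hypothesis on representations in Theorem 1 cannot be weakened.

**Proposition 3.2.** *If a unital $C^*$-algebra $A$ has a nonzero finite-dimensional representation, then $G_1(A)\to G_\infty(A)$ is not an integral homology isomorphism. Hence, for $A$ of stable rank one, this map is an integral homology isomorphism if and only if $A$ has no such representation.*

*Proof.* Take a unital representation $A\to\mathbf M_d$. The Chern class $c_{2d}$ pulls back to a class in $H^{4d}(G_\infty(A);\mathbb Z/2)$. This class vanishes on $G_1(A)$, where the representation has dimension $d$. On the subgroup $\{\pm1_2\}\subseteq G_2(A)$ it restricts to $t^{2d}\neq0$, where $t$ generates $H^2(\mathbb Z/2;\mathbb Z/2)$. So restriction to $G_1(A)$ is not injective on mod $2$ cohomology. The last assertion follows from this and Theorem 1. $\square$

Our argument covers all non-unital $\mathcal Z$-stable algebras. For other non-unital pure algebras it requires an admissible algebra containing them as an ideal, so we do not settle the following here.

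**Question 3.3.** Does Theorem 1(a) hold for every non-unital pure $C^*$-algebra $I$?
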